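\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ex}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}

\title{Tight mixing of the flip chain over non-crossing spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the flip chain for non-crossing spanning trees of $n+1$ points in convex position has mixing time $\Theta(n^2)$. Its relaxation time, log-Sobolev time and $\ell^\infty$ mixing time have the same order, and there is no cutoff. The upper bound comes from an inequality between the chain and the rotation of the polygon. The lower bound uses a test function built from complex polynomials with three critical values.
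\end{abstract}
\maketitle

\section{Introduction}

A \emph{non-crossing spanning tree} (NCST) of a planar point set is a spanning tree whose straight-line edges meet only at common endpoints. A \emph{flip} exchanges one edge for another so that the result is again an NCST. Any two NCSTs are joined by linearly many flips \cite{AF96}, and the constant has been studied closely for points in convex position \cite{BKUV}.

Random flips give the \emph{flip chain} $P_\FM$. One step deletes a uniformly random edge, and then inserts an edge chosen uniformly among those that complete an NCST. The stationary distribution $\pi$ is uniform. Anand, Feng, Freifeld, Guo, Jerrum and Wang \cite{AFFGJW} proved that for $n+1$ points in convex position the chain mixes in $O(n^8\log n)$ steps. They noted the lower bound $\Omega(n)$ and asked for the correct order. We determine it up to a constant factor.

Let $t_{\rm mix}(\varepsilon)$ be the worst-case time to come within total variation distance $\varepsilon$ of $\pi$. Let $t_\infty(\varepsilon)$ be the first $t$ such that $|P_\FM^t(S,T)/\pi(T)-1|\le\varepsilon$ for all trees $S,T$.

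\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all large $n$ and all $0<\varepsilon\le1/4$, the flip chain on $n+1$ points in convex position satisfies
\[
cn^2\log(1/\varepsilon)\le t_{\rm mix}(\varepsilon)\le t_\infty(\varepsilon)\le Cn^2\log(1/\varepsilon).
\]
Its spectral gap and its log-Sobolev constant are both $\Theta(n^{-2})$.
\end{theorem}

In particular the chain has no cutoff. The proof gives the same theorem for the flip walk on quadrangulations of a convex $(2n+2)$-gon, which resamples a random diagonal at each step.

\subsection{Technical overview}

We view an NCST as a quadrangulation and work with its local moves, which we call \emph{slides}. Several estimates lose a power of a vertex degree, and bounding all degrees by a maximum would cost at least logarithmic factors. Section~\ref{sec:weights} avoids this loss. It shows that the energy of a slow eigenfunction grows by only a constant factor when it is weighted by exponentials of the nearby degrees.

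For the upper bound, let $\rho$ rotate the polygon by one vertex, and let each diagonal be resampled at rate one. We prove that an eigenfunction with eigenvalue $\lambda$ and $f\circ\rho=e^{\ii\theta}f$ has $|e^{\ii\theta}-1|=O(\lambda)$. The point is that the bound is linear in $\lambda$, and not in $\sqrt\lambda$. It follows that an arbitrary rotation costs only $O(n)$ times the Dirichlet form. Rotations of sub-polygons suffice to change the large-scale shape of the tree, which gives the spectral gap. A family of defective log-Sobolev inequalities then shows that every starting state is forgotten within a bounded number of relaxation times.

For the lower bound, we encode an NCST by a polynomial $p$ of degree $n$ with three prescribed critical values. The test function is a coefficient of the conformal map inverse to $p^{1/n}$ near infinity. A slide changes this coefficient by at most the squared diameter of a small piece of the plane, up to a constant. Such coefficients are holomorphic in the critical values and homogeneous of degree $O(1/n)$. This forces the fourth powers of the diameters to have expected sum $O(1/n)$.

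\subsection{Related work}

The proof in \cite{AFFGJW} compares the flip chain with a version of Wilson's lattice path chain \cite{Wil04}. Its main step simulates the shift of a subtree by flips, and our rotations are close relatives of those shifts. For triangulations of a convex polygon, Molloy, Reed and Steiger \cite{MRS97} proved a lower bound of $\Omega(n^{3/2})$. The upper bound went from $\widetilde O(n^5)$ \cite{MT97} to $\widetilde O(n^3)$ \cite{EF23}, and a recent preprint of Alev, Frishberg, Sarantis and Tetali \cite{AFST} gives $\widetilde O(n^2)$. Like the last two papers we decompose at a central face, but we do not use their flows. F\'eray and Teyssier \cite{FT26} found the exact order of mixing for a different chain on trees, the Aldous chain on cladograms.

Several of our tools are adapted from other areas. Lemma~\ref{lem:agmon} is an estimate of Agmon type \cite{Agm82}. Bounding a non-symmetric form by decomposing it into local circulations is the usual route to a sector condition \cite{Var95}. The passage from defective log-Sobolev inequalities to uniform bounds goes back to Davies and Simon \cite{DS84}. The correspondence between cacti and polynomials is classical \cite{LZ04}. Its version with two critical values gives the \emph{true trees}, whose geometry has been studied by quasiconformal and modulus estimates \cite{Bis14,ILRS}.

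\subsection{Open problems}

Our constants are not explicit, and we do not know whether $n^2$ times the spectral gap converges. It would also be interesting to know whether the test functions of Section~\ref{sec:lower} approximate eigenfunctions.

\section{Markov chains and functional inequalities}\label{sec:prelim}

Throughout, $c$ and $C$ denote positive constants, which are absolute unless they carry a subscript showing a dependence. Norms and inner products are those of $L^2(\pi)$. A reversible chain $P$ has Dirichlet form $\cE_P(f)=\langle f,(I-P)f\rangle$. Its spectral gap is $\lambda(P)=\inf\cE_P(f)/\Var f$. Its log-Sobolev constant is $\inf\cE_P(f)/\Ent f^2$, where $\Ent F=\Ex[F\log F]-\Ex F\log\Ex F$, and is at most $\lambda(P)/2$. By \cite[Theorem 12.5]{LP17},
\begin{equation}\label{eq:rel}
t_{\rm mix}(\varepsilon)\ge(1/\lambda(P)-1)\log(1/(2\varepsilon)).
\end{equation}
We use three standard facts \cite[Chapters 4 and 5]{BGL14}. Under a product measure, variance and entropy are at most the sums of their expected one-coordinate versions (\emph{tensorisation}). For $F\ge0$ and real $\phi,f$,
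\begin{align}
\Ex[F\phi]&\le\Ent F+\Ex F\cdot\log\Ex e^\phi,\label{eq:gibbs}\\
\Ent f^2&\le\Ent(f-\Ex f)^2+2\Var f.\label{eq:rothaus}
\end{align}
The last inequality is Rothaus's lemma.

\section{Fuss-Catalan structures}

Label the points $0,\dots,n$ in cyclic order. The set $\Omega_n$ of NCSTs has $C_{2,n}=\frac1{2n+1}\binom{3n}n$ elements. By Stirling's formula, $\hat C_n:=(4/27)^nC_{2,n}\sim cn^{-3/2}$.

\subsection{Quadrangulations}

Colour the points black, and put a white vertex between each two consecutive points. This gives a convex polygon with $N=2n+2$ sides. A quadrangulation of it has $n$ faces and $n-1$ diagonals. Joining the two black corners of every face is the standard bijection from quadrangulations to $\Omega_n$, and we identify the two sets. The words \emph{face}, \emph{side} and \emph{diagonal} refer to the quadrangulation.

The \emph{dual tree} has the faces as nodes and the sides of the polygon as leaves. Rooted at a side, it is a ternary tree. Deleting a face leaves four \emph{branches}. If they have $k_1,\dots,k_4$ faces, then they contain $s_i=2k_i+1$ sides of the polygon, and the face appears with probability
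\begin{equation}\label{eq:face}
\frac4{27\hat C_n}\prod_i\hat C_{k_i}\asymp n^{3/2}\prod_is_i^{-3/2}.
\end{equation}
A sub-polygon \emph{occurs} in $T$ if it is a union of faces of $T$. Given that it occurs, and given everything outside it, its quadrangulation is uniform.

A \emph{slide} replaces the diagonal of an occurring hexagon by one of the other two. In the NCST, it replaces one of two sides of an empty triangle by the third side.

\begin{fact}\label{fact:fan}
From any quadrangulation with $m$ faces, the one with all diagonals at a given vertex $x$ can be reached by fewer than $m$ slides, each creating a diagonal at $x$.
\end{fact}

Indeed, until we are done, some face containing $x$ is adjacent to a face not containing $x$, and we slide in their union.

For a hexagon $H$, let $D_Hf(T)$ be $f(T)$ minus the average of $f$ over the three diagonals of $H$ if $H$ occurs in $T$, and $0$ otherwise. Each $D_H$ is an orthogonal projection, and $D_H,D_{H'}$ commute when $H,H'$ have disjoint interiors. Put
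\[
\cL=\sum_HD_H,\qquad
\cE(f)=\sum_H\|D_Hf\|^2=\frac16\Ex\sum_{T'\sim T}|f(T)-f(T')|^2,
\]
where $T'\sim T$ means that the two differ by a slide. Let $\gamma_n$ be the least constant such that $\Var f\le\gamma_n\cE(f)$ on $\Omega_n$. We will show that $\gamma_n=\Theta(n)$.

\subsection{Cacti}

A \emph{cactus} of size $n$ is a triple of permutations of $[n]$ with $\sigma_3\sigma_2\sigma_1=(1\,2\cdots n)$ and with $2n+1$ cycles in total, counting fixed points. We call the elements of $[n]$ \emph{sheets}, and give colour $i$ to the cycles of $\sigma_i$. Joining each sheet to its three cycles gives a plane tree, rooted at sheet $1$, in which every sheet sees the colours $1,2,3$ in cyclic order. Each such rooted tree comes from exactly one cactus \cite[Chapter 1]{LZ04}. Deleting the root leaves three possibly empty cacti, so there are $C_{2,n}$ cacti of size $n$.

Root an NCST at $0$. The descendants of $v\in[n]$, including $v$, form an interval $[l_v,r_v]$. A child is \emph{left} or \emph{right} according as it is smaller or larger than its parent. Let the cycles of $\sigma_1,\sigma_2,\sigma_3$ be the classes, in increasing order, of the following three relations on $[n]$:
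\[
\text{equal }r_v;\qquad\text{same parent and same side of it};\qquad\text{equal }l_v.
\]

\begin{lemma}\label{lem:cactus}
This is a bijection from $\Omega_n$ to the cacti of size $n$. For each slide $T\sim T'$ there is a set $Y$ of at most $28$ sheets outside which all $\sigma_i^{\pm1}$ agree for $T$ and $T'$. For fixed $T$, each sheet lies in $Y$ for $O(1)$ slides.
\end{lemma}

\begin{proof}
Note that $\sigma_1^{-1}(v)$ is the parent of $v$ if $v$ is the last right child of a non-root vertex, and is $r_v$ otherwise. Likewise $\sigma_3(v)$ is the parent if $v$ is a first left child, and is $l_v$ otherwise. If $x$ has right children, then $\sigma_1,\sigma_2,\sigma_3$ take it to the last of them, then to the first, then to $x+1$. Otherwise $\sigma_1(x)$ is the highest vertex $y$ with $r_y=x$. If $y$ has a next sibling $y'$ on its side, we continue to $y'$ and $l_{y'}=x+1$. If $y$ is a last left child, we end at its parent $x+1$. In the remaining case $y$ is the last child of $0$, so $x=n$ and we end at $1$. Thus the product is right.

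The number of cycles of $\sigma_2$ is one more than the total number of last right children and first left children of non-root vertices. Hence there are $2n+1$ cycles in all. The cycles determine all $l_v$ and $r_v$, hence the tree, so the map is bijective by counting.

Consider a slide in a triangle $uvw$, where $u$ is nearest the root and $v<w$. Only $v$ and $w$ can change their parents or descendants, so the three partitions are unchanged on $[n]\setminus\{v,w\}$. Delete the triangle's edges, and let $[l,g]$ and $[g+1,r]$ be the components of $v$ and $w$. Put $r^*=u$ if $0<u<v$ and $r=r_u$, and $r^*=r$ otherwise. Put $l^*=u$ if $u>w$ and $l=l_u$, and $l^*=l$ otherwise. Then
\[
\begin{array}{l|cccc}
&\sigma_1^{-1}v&\sigma_1^{-1}w&\sigma_3v&\sigma_3w\\\hline
v,w\text{ siblings}&g&r^*&l^*&g+1\\
w\text{ a child of }v&r^*&v&l^*&g+1\\
v\text{ a child of }w&g&r^*&w&l^*
\end{array}
\]
In all three cases, the sequence $(x,\sigma_1x,\sigma_2\sigma_1x,x+1)$ meets $\{v,w\}$ exactly when $x$ is one of $v-1,v,w-1,w,g,r^*,l^*-1$ modulo $n$. All other such sequences are therefore unchanged. Let $Y$ be the union of these seven sequences in $T$. Each sheet of $Y$ is within three steps of $v$ or $w$, and the edge from a given vertex to its parent takes part in at most eight slides.
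\end{proof}

\section{Slide move versus flip move}\label{sec:weights}

Suppose that the hexagon $H$ occurs in $T$, and let $v$ be a vertex of either colour. Let $k_H(v)$ be the number of faces outside $H$ that contain $v$. Let $d_H(v)$ be the dual distance from $H$ to the nearest face containing $v$. There are $O(3^d)$ vertices with $d_H(v)=d$. For a small constant $\kappa>0$, fixed in the next lemma, define
\[
W_H=\sum_v4^{-d_H(v)}e^{\kappa k_H(v)},\qquad
\cE_W(f)=\sum_H\Ex\big[W_H|D_Hf|^2\big].
\]
The goal of this section is to show that these weights are harmless.

\begin{lemma}\label{lem:agmon}
If $\kappa$ is small enough, then $\cL f=\lambda f$ and $\lambda\le1$ imply $\cE_W(f)\le C\cE(f)$.
\end{lemma}

We first record how the two forms relate to the flip chain.

\begin{lemma}\label{lem:compare}
The matrix $P_\FM$ is positive semidefinite, and $c\,\cE(f)\le n\,\cE_\FM(f)\le C\cE_W(f)$.
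\end{lemma}

\begin{proof}
The matrix $nP_\FM$ is the sum, over forests obtained by deleting one edge, of the projections that average over the completions of the forest. The region between the two components of a forest is bordered by two paths, with $a$ and $b$ vertices. The completions form an $a\times b$ grid whose edges are slides, and each slide lies in exactly one grid. The nonzero Laplacian eigenvalues of the grid lie in $[(a+b)^{-2},8]$. Finally, $a+b$ is the sum of the numbers of faces at the two white corners of the face of the deleted edge. So $(a+b)^2\le CW_H$ for the hexagon $H$ of any slide in the grid.
\end{proof}

\subsection{Large degrees cost energy}

Write $\deg v$ for the number of faces containing $v$.

\begin{lemma}\label{lem:hardy}
For every $n$, vertex $v$ and real $g$ on $\Omega_n$, we have $\Ex[g^2\deg v]\le C(\|g\|^2+\cE(g))$.
\end{lemma}

\begin{proof}
Root the dual tree at a side containing $v$, so that the faces at $v$ form its leftmost path. Address nodes by words over $\{1,2,3\}$, and call a word \emph{present} if all its proper prefixes are faces. Put $\cE^*(g)=\sum_H2^{-\mathrm{depth}(H)}\|D_Hg\|^2$, using the depth of the upper face of $H$. We claim that
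\begin{equation}\label{eq:local}
\Ex[g^2\one_{\deg v\ge80}]\le\tfrac78\|g\|^2+C\cE^*(g).
\end{equation}
Applying this in the subtree at the word $1^i$, conditionally on the rest, gives
\[
\Ex[g^2\one_{\deg v\ge i+80}]\le\tfrac78\Ex[g^2\one_{\deg v\ge i}]+C\cE^*_i(g),
\]
where $\cE_i^*$ counts only hexagons in that subtree and measures depth from $1^i$. Since $\sum_{i\ge0}\cE_i^*\le2\cE$, summing over $i$ proves the lemma.

To prove \eqref{eq:local}, let $\|g\|=1$, $\nu=g^2\pi$ and $\delta=\cE^*(g)^{1/2}$. Put $m_d=3^{-d}\sum_{|w|=d}\nu(w\text{ is present})$. As $m_d=0$ for $d>n$, the rule $\Lambda(q^d)=m_d$ defines a linear functional on formal power series in $q$.

Let $S$ be a ternary tree with $s$ nodes. Say that $S$ \emph{occurs at} $w$ if $w$ is present and $wx$ is a face for every node $x$ of $S$. Then
\begin{equation}\label{eq:pattern}
\Big|3^{-d}\sum_{|w|=d}\nu(S\text{ occurs at }w)-m_{d+s}\Big|\le C2^s(2/3)^{d/2}\delta.
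\end{equation}
Indeed, if $S$ and $S'$ differ by a slide, that slide is a bijection $T\mapsto T'$ between their occurrence events at $w$. Factor $g(T)^2-g(T')^2$ and apply Cauchy--Schwarz over $(w,T)$. Different words $w$ use different hexagons, so the two averages differ by at most $C3^{-d/2}2^{(d+s)/2}\delta$. By Fact~\ref{fact:fan}, any two trees with $s$ nodes are at most $2s$ slides apart. Finally, $m_{d+s}$ is a mean of these averages over paths with $s$ nodes.

Now take $S$ with $j$ nodes, and choose $j+1$ of its $2j+1$ leaves. The probability that $S$ occurs at $w$ and that none of the chosen leaves is a face is nonnegative. Inclusion--exclusion and \eqref{eq:pattern} give
\[
\Lambda\big(q^{d+j}(1-q)^{j+1}\big)\ge-C8^j(2/3)^{d/2}\delta.
\]
Let $x=q^{40}$. Expanding $1-x=(1-q)(1+q+\dots+q^{39})$, we get
\[
\Lambda\big(x^j(1-x)^{j+1}\big)\ge-C\,320^j(2/3)^{39j/2}\delta\ge-C8^{-j}\delta.
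\]
The Catalan numbers $\mathrm{Cat}_j$ satisfy $\sum_{j\ge0}\mathrm{Cat}_jx^j(1-x)^{j+1}=1$ as formal power series. Hence
\[
\tfrac34-x^2=\tfrac34(1-x)+\sum_{j\ge1}\big(\mathrm{Cat}_{j-1}-\tfrac14\mathrm{Cat}_j\big)x^j(1-x)^{j+1},
\]
and the $j$-th coefficient lies in $[0,4^j]$. Applying $\Lambda$ gives $m_{80}\le3/4+C\delta$. By \eqref{eq:pattern} with $d=0$, we conclude that $\nu(\deg v\ge80)\le3/4+C\delta\le7/8+C\delta^2$.
\end{proof}

\subsection{Remove the weights}

\begin{proof}[Proof of Lemma~\ref{lem:agmon}]
We may assume that $f$ is real. Constants in this proof do not depend on $\kappa\le1$. Fix $H$ and $v$, and write $g=D_Hf$, $k=k_H(v)$, $d=d_H(v)$ and $w^2=4^{-d}e^{\kappa k}$. Let $\cL^H$ and $\cE^H$ be the parts of $\cL$ and $\cE$ that come from hexagons with interior disjoint from $H$. Multiplication by $w$ commutes with $D_H$, and so does $\cL^H$. Therefore
\begin{equation}\label{eq:commute}
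\langle w^2g,\cL^Hg\rangle=\lambda\|wg\|^2-\sum_{H'\text{ overlapping }H}\langle w^2g,D_{H'}f\rangle.
\end{equation}
When $H$ occurs, at most seven occurring hexagons overlap it, and their weights for $v$ are within a constant factor of $w$. So the sum of \eqref{eq:commute} over $H$ and $v$ is at most $C\sum_{H,v}\|wg\|^2$.

A slide outside $H$ changes $k$ and $d$ by at most one each. Only $O(k)$ slides change $k$, and only $O(d)$ change $d$. The identity
\[
(wg-w'g')^2=(w^2g-w'^2g')(g-g')+(w-w')^2gg'
\]
thus gives $\cE^H(wg)\le\langle w^2g,\cL^Hg\rangle+C\Ex[(\kappa^2k+d)w^2g^2]$. The vertex $v$ lies in at most two of the six polygons outside $H$. Lemma~\ref{lem:hardy}, applied in these, gives $\Ex[kw^2g^2]\le C(\|wg\|^2+\cE^H(wg))$. Summing, we find a constant $C_1$ such that
\[
S_1\le C_1(S_0+\kappa^2S_1),\quad\text{where}\quad
S_1=\sum_{H,v}\Ex[kw^2g^2],\quad S_0=\sum_{H,v}\Ex[(1+d)w^2g^2].
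\]
Choose $\kappa$ with $C_1\kappa^2\le1/2$ and $e^{4\kappa C_1}\le1.1$. Then $S_1\le2C_1S_0$, so the terms with $k\ge4C_1(1+d)$ make up at most half of $S_0$. The others have $w^2\le4^{-d}1.1^{1+d}$. Hence
\[
\cE_W(f)\le S_0\le C\sum_{d\ge0}(1+d)(3.3/4)^d\,\cE(f).\qedhere
\]
\end{proof}

\section{Spectral gap and entropy of the slide chain}

\subsection{Rotations}

Let $\rho$ rotate quadrangulations by one vertex, ignoring colours.

\begin{proposition}\label{prop:rot}
For all $n$, $j$ and $f$, we have $\|f\circ\rho^j-f\|^2\le Cn\,\cE(f)$.
\end{proposition}

A set $X$ of diagonals of $T$ cuts the polygon into cells. Let $\rho_X$ keep $X$ fixed and rotate the quadrangulation of each cell by one vertex of that cell. We interpolate between $\rho$ and the identity by adding diagonals to $X$.

One step of this interpolation is the \emph{roll} $r_e=\rho^{-1}\rho_{\{e\}}$ at a diagonal $e=uv$. Number the vertices modulo $N$. The roll replaces $e$ by $(u-1,v-1)$. Diagonals at $v$ inside the cell $[u,v]$ have that endpoint moved to $u-1$. Diagonals at $u$ inside $[v,u]$ have that endpoint moved to $v-1$. Nothing else changes. Define
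\[
Jg(T)=\sum_{e\in T}\big(g(r_eT)-g(T)\big).
\]
The matrix $J$ has zero row sums. It also has zero column sums, because rolling is a bijection on quadrangulations with a marked diagonal.

\begin{lemma}\label{lem:roll}
For complex $f$ and $g$, we have $|\langle f,Jg\rangle|\le C(\cE_W(f)+\cE_W(g))$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rot}]
Let $X$ be a uniform set of $m$ diagonals of $T$, and put $\Phi_m=\Ex[f(T)\overline{f(\rho_XT)}]$. We have $\rho_{X\cup\{e\}}=\rho_Xr_e$, where the roll is taken in the cell of $e$. Hence
\[
\Phi_{m+1}-\Phi_m=\frac1{n-1-m}\Ex\sum_{\text{cells }R}f(T)\,\overline{J^R(f\circ\rho_X)(T)},
\]
where $J^R$ is the matrix $J$ of the polygon $R$. Given $X$, the cells are independent and uniform, so Lemma~\ref{lem:roll} applies in each. The weighted form of a cell is invariant under $\rho_X$, and its weights are at most those of the whole polygon. A given diagonal avoids $X$ with probability $(n-1-m)/(n-1)$. So $|\Phi_{m+1}-\Phi_m|\le C\cE_W(f)/(n-1)$, and
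\[
|\langle f,f\circ\rho-f\rangle|=|\Phi_0-\Phi_{n-1}|\le C\cE_W(f).
\]
As $\rho$ commutes with $\cL$, there is an orthonormal basis of functions with $\cL f=\lambda f$ and $f\circ\rho=e^{\ii\theta}f$. Lemma~\ref{lem:agmon} gives $|e^{\ii\theta}-1|\le C\lambda$ if $\lambda\le1$, and this is trivial if $\lambda>1$. Since $e^{\ii\theta}$ is an $N$-th root of unity, either $e^{\ii\theta}=1$ or $\lambda\ge c/n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:roll}]
We first split $J$ into local circulations. For $e=uv\in T$, list the $a$ faces at $v$ in $[u,v]$ and the $b$ faces at $u$ in $[v,u]$, starting from $e$. For $1\le i\le a$ and $1\le j\le b$, let $R_{ij}$ be the union of the first $i$ and the first $j$ of them. Let $T_{ij}$ be the result of rolling at $e$ within $R_{ij}$, and put $T_{i0}=T_{0j}=T_{00}=T$. Since $T_{ab}=r_eT$,
\[
g(r_eT)-g(T)=\sum_{i,j}\big(g(T_{ij})-g(T_{i-1,j})-g(T_{i,j-1})+g(T_{i-1,j-1})\big).
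\]
Collecting the terms with $R_{ij}=R$ gives $J=\sum_RJ_R$. Here $J_R$ vanishes unless $R$ occurs, and otherwise acts on the inside of $R$ by a matrix that depends only on the number $m$ of faces of $R$. This matrix has zero row sums. It has zero column sums by induction on $m$: in a polygon with $m$ faces, it is $J$ minus the terms of the proper sub-polygons.

Fix $R$ and the quadrangulation outside it. In a term of $J_R$, the diagonal $e$ determines $T$, so there are $O(m^2)$ terms. Form a graph by joining $T$ to the four quadrangulations in its term. Since row and column sums vanish, we may subtract a constant from $f$ and from $g$ on each component of this graph. Make both vanish at one vertex of each component. By Cauchy--Schwarz along paths,
\[
\Big|\sum_{T,T'}J_R(T,T')f(T)\overline{g(T')}\Big|\le Cm^4\sum_{\text{edges }TT'}\big(|f(T)-f(T')|^2+|g(T)-g(T')|^2\big).
\]
Each edge is a roll within some $R'\subseteq R$. By Fact~\ref{fact:fan}, it can be replaced by at most $2m$ slides, passing through the quadrangulation of $R'$ with all diagonals at $u$. Along the way, every diagonal inside $R$ contains $u$, $v$ or the predecessor of one of them in $R'$. Call $R$ \emph{thin} in $T$ if it occurs and some four vertices meet all diagonals inside it. We have shown that
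\[
|\langle f,Jg\rangle|\le C\sum_H\Ex\Big[\big(|D_Hf|^2+|D_Hg|^2\big)\sum_{\text{thin }R\supseteq H}m(R)^7\Big].
\]

It remains to bound the inner sum by $CW_H$. Put $L=\log W_H\ge1$. A thin $R$ is the union of at most four runs $F_i$ of consecutive faces around vertices $v_i$. We can order them so that $v_1\in H$ and each later run shares a face with an earlier one. The definition of $W_H$ gives
\[
|F_i|\le2+k_H(v_i)\le C(L+d_H(v_i))\le C(L+|F_1|+\dots+|F_{i-1}|).
\]
So $m(R)\le CL$. Each $v_i$ is a corner of $H$ or of an earlier face, so each run can be chosen in $O(L^3)$ ways. The sum is therefore $O(L^{19})=O(W_H)$.
\end{proof}

Rotations allow us to change the large-scale shape. Mark a fixed root side and a uniform set of $k-1$ other sides. The \emph{shape} is the rooted plane tree spanned by the marks in the dual tree, with nodes of degree two suppressed. It is \emph{binary} if it has no node of degree four. Let $\phi_S(T)$ be the probability, given $T$, that the shape is $S$.

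\begin{lemma}\label{lem:shape}
If $\Ex f=0$, then $|\langle f,\phi_S\rangle|\le C_k\big(\sqrt{n\cE(f)}+n^{-1/4}\|f\|\big)$ for every shape $S$ with $k$ marks.
\end{lemma}

\begin{proof}
We show by induction on $k$ that, for all $n$, all $f$ and all binary $S,S'$,
\begin{equation}\label{eq:shape}
|\langle f,\phi_S-\phi_{S'}\rangle|\le C_k\sqrt{n\cE(f)}.
\end{equation}
There is nothing to prove for $k\le3$. Suppose first that $S'$ is $S$ rooted at another mark. Rotating $T$ and the marks until that mark becomes the root is a measure-preserving bijection, and the angle depends only on the marks. So Proposition~\ref{prop:rot} gives \eqref{eq:shape}.

Suppose next that $S$ and $S'$ differ only in one branch of a node, and that this branch avoids the root. Condition on the face of this node, and on the quadrangulation and the marks outside the branch. The branch is then a uniform quadrangulation with fewer than $k$ uniform marks, counting its root. The induction hypothesis and Cauchy--Schwarz give \eqref{eq:shape}.

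These two operations connect all binary shapes. Indeed, binary shapes are triangulations of a $k$-gon. A diagonal flip is a rotation when $k=4$, and leaves some triangle unchanged when $k\ge5$.

By \eqref{eq:face} and rotation invariance, the probability that four marks lie in four different branches of a face is at most $C_kn^{5/2}\sum\prod_i(s_i^{-1/2}/n)\le C_kn^{-1/2}$. The sum is over $s_1+\dots+s_4=N$. Hence $\|\phi_S\|\le C_kn^{-1/4}$ for non-binary $S$. The lemma now follows from \eqref{eq:shape} and $\sum_S\phi_S=1$.
\end{proof}

\subsection{The central face}

The \emph{median} of three sides is the face that has them in three different branches. The \emph{central face} $Q$ is the median of the sides numbered $0$, $\lfloor N/3\rfloor$ and $\lfloor2N/3\rfloor$. For large $n$, each of its branches has at most $3n/4$ faces.

We want to resample $Q$ inside a small sub-polygon $P$. For $Q\subseteq P$, let $s_i'=2k_i'+1$ be the number of sides of $P$ in the $i$-th branch of $Q$ within $P$. Call $(P,Q)$ \emph{good} if $Q\subseteq P$ and $s_i'\ge\eta s_i$ for all $i$.

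\begin{lemma}\label{lem:select}
For some constant $\eta>0$ and all large $n$, there is a randomised procedure with the following properties. Given $T$, it either fails or returns a sub-polygon $P$ occurring in $T$, which has at most $n/100$ faces and is bounded by $O(1)$ diagonals.
\begin{enumerate}
\item[(a)] Given the output $P$ and the part of $T$ outside $P$, the inside of $P$ is uniform.
\item[(b)] For every $T$, with probability at least $0.99$ it returns $P$ such that $(P,Q)$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a large integer $M$, and put $\alpha=2^{-M}/1000$ and $t_0=\lceil\alpha N\rceil$. Start with the whole polygon as $P$. While $P$ has more than $N/100$ sides, do the following. Choose a uniform side $x$ of $P$. Choose $t=2^it_0$, where $0\le i<M$, with probability proportional to $2^{-i}$. Let $Q'$ be the median of the sides $x-t,x,x+t$ of $P$. Fail if $Q'=Q$, and otherwise replace $P$ by the component of $P\setminus Q'$ that contains $Q$. Also fail if more than $1/\alpha$ steps are needed.

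The corners of $Q'$ determine whether $Q'=Q$, and if not, which component contains $Q$. So a history imposes on $T$ only that some faces outside $P$ appear. This proves (a).

Each completed step reduces the number of sides by at least $t$, and $\Ex t\ge Mt_0/2$. By Wald's identity the expected number of steps is at most $2/(\alpha M)$, even without the limit on steps. So that limit is exceeded with probability at most $2/M$.

Call a step \emph{bad} if $Q'=Q$ or if it multiplies some $s_i'$ by less than $\alpha$. In each branch, the faces whose choice would be bad form a path starting next to $Q$. Fewer than $\alpha s_i'$ sides of the branch do not lie beyond the last face of this path. If $Q'$ is an earlier face of the path, one of $x-t,x,x+t$ is among those sides. Over all branches, this has probability at most $3\alpha$. At most five bad faces remain. To choose a given face, $x$ must lie in a branch of it with $s<2t$ sides. Since $s\Pr(2t>s)\le4t_0$, this has probability $O(\alpha)$. So a bad step occurs with probability $O(1/M)$, and (b) holds with $\eta=\alpha^{1/\alpha}$ once $M$ is large.
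\end{proof}

Write $\Ex_P$ and $\Ent_P$ for the mean and entropy over the inside of $P$, and $\mathcal G$ for the event in (b). By \eqref{eq:face}, every function $h$ of $Q$ satisfies
\begin{equation}\label{eq:ratio}
\Ex_P[h\one_{\mathcal G}]=\Ex[h\psi_P],\qquad\text{where}\quad
\psi_P(Q)=\one_{(P,Q)\text{ good}}\,\frac{\hat C_n}{\hat C_{|P|}}\prod_i\frac{\hat C_{k_i'}}{\hat C_{k_i}}\le C
\end{equation}
and $|P|$ is the number of faces of $P$. On the right, $P$ is fixed and $Q$ has its law under $\pi$.

\subsection{Bound the spectral gap}

\begin{proposition}\label{prop:gap}
We have $\gamma_n=O(n)$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of $n$ along which $\gamma_n/n\to\infty$ and $\gamma_m\le(m/n)\gamma_n$ for all $m\le n$. Take $f$ with $\Ex f=0$, $\|f\|=1$ and $\cE(f)=1/\gamma_n$. Put $h=\Ex[f\mid Q]$. Tensorisation over the branches gives $\|f-h\|^2\le3/4$, so $\Ex[fh]\ge1/4$. By Lemma~\ref{lem:select},
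\[
|\Ex[fh\one_{\mathcal G^c}]|\le0.01,\qquad
|\Ex[(f-\Ex_Pf)h\one_{\mathcal G}]|\le(\gamma_n\cE(f)/100)^{1/2}=0.1.
\]
Thus $\Ex\big[\Ex_Pf\cdot\Ex_P[h\one_{\mathcal G}]\big]\ge1/8$. By \eqref{eq:ratio}, for each $n$ some possible output $P$ has
\begin{equation}\label{eq:corr}
|\langle f,\psi_P\rangle|=|\langle h,\psi_P\rangle|\ge1/8.
\end{equation}
We contradict this by approximating $\psi_P$ by a function of the shape.

Let $b\le a$ be the two smallest of the branch sizes $s_i$ of $Q$. The other two are of order $n$ and can be chosen in $O(n)$ ways. Once the sizes are given, $Q$ has $O(a)$ positions, because one of the two small branches contains one of the three defining sides. By \eqref{eq:face}, the pair $(a,b)$ has probability $O((na)^{-1/2}b^{-3/2})$. Hence $b$ is tight and $\Pr(a\le\delta n)=O(\sqrt\delta)$.

Place the vertices evenly on $\mathbb R/\mathbb Z$. Let $x(Q)$ be the triple of corners left after dropping one endpoint of the smallest branch. On the event $a\ge\delta n$, each triple has probability at most $C_\delta n^{-3}$, again by \eqref{eq:face}. So every subsequential limit law of $x(Q)$ is absolutely continuous.

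The vertices of $P$ form $O(1)$ runs of consecutive vertices. Pass to a subsequence along which these runs converge to closed arcs, with union $A$. For a triple $x$ cutting the circle into arcs $I_1,I_2,I_3$, put
\[
\psi(x)=|A|^{3/2}\prod_i\big(|I_i|/|I_i\cap A|\big)^{3/2}
\]
if $x\subset A$ and $|I_i\cap A|\ge\eta|I_i|$ for all $i$, and $\psi(x)=0$ otherwise. This function is bounded and almost everywhere continuous. With probability tending to one, the smallest branch contains no end of a run. It follows that $\psi_P(Q)-\psi(x(Q))\to0$ in probability.

Now take $k$ marks, ranked $0,\dots,k-1$ from the root side, and let $n\to\infty$ and then $k\to\infty$. With probability tending to one, the mark of rank $i$ is within $o(1)$ of $i/k$ for all $i$, and $Q$ is the median of the marks of ranks $0,\lfloor k/3\rfloor,\lfloor2k/3\rfloor$. The shape tells which ranks lie in each branch of this median, so it determines $x(Q)$ up to $o(1)$. Consequently, for some fixed $k$ and all large $n$ in the subsequence, $\psi_P$ is within $1/16$ in $L^2$ of a bounded function of the shape. As $n\cE(f)\to0$, Lemma~\ref{lem:shape} gives $|\langle f,\psi_P\rangle|\le1/16+o(1)$, contrary to \eqref{eq:corr}.
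\end{proof}

\subsection{Bound the entropy}

Let $A(n,\beta)$ be the least $A\ge0$ such that $\Ent f^2\le A\cE(f)+\beta\|f\|^2$ for all $m\le n$ and all $f$ on $\Omega_m$.

\begin{proposition}\label{prop:ent}
There is a constant $\beta_0$ such that $A(n,0)\le Cn$ and $A(n,7^j\beta_0)\le C(0.77)^jn$ for all $j\ge0$.
\end{proposition}

\begin{proof}
Let $n$ be large, $F=f^2$, $\Ex F=1$ and $h=\Ex[F\mid Q]$. Then $\Ent F=\Ex\Ent(F\mid Q)+\Ex[F\log h]$. Since Lemma~\ref{lem:select}(b) holds for every $T$, we have $\Ex[F\log h]\le2\Ex[F\log(1+h\one_{\mathcal G})]$. By \eqref{eq:ratio}, $\Ex_P[1+h\one_{\mathcal G}]\le C$. Applying \eqref{eq:gibbs} inside $P$ gives
\[
\Ent F\le\Ex\Ent(F\mid Q)+2\Ex\Ent_PF+\beta_0,
\]
where $\Ent_P$ is zero if the procedure fails. Enlarge $\beta_0$ so that $\Ent F\le\beta_0$ for the finitely many small $n$. Tensorisation over the four branches now yields
\begin{equation}\label{eq:rec}
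A(n,6\beta+\beta_0)\le A(3n/4,\beta)+2A(n/100,\beta).
\end{equation}
By \eqref{eq:rothaus} and Proposition~\ref{prop:gap}, $A(n,0)\le A(n,\beta_0)+Cn$. Together with \eqref{eq:rec} for $\beta=0$, this gives $A(n,0)\le Cn$ by induction on $n$. The second claim follows from \eqref{eq:rec} by induction on $j$.
\end{proof}

\section{A slowly varying function}\label{sec:lower}

This section proves the matching bound. We assume throughout that $n$ is large.

\begin{proposition}\label{prop:lower}
We have $\gamma_n=\Omega(n)$.
\end{proposition}

We use the following classical results \cite{Ahl73,Pom92}. If $\varphi$ is univalent on the unit disc $\mathbb D$, then its image contains the disc of radius $|\varphi'(0)|/4$ about $\varphi(0)$, and $c(1-|\xi|)\le|\varphi'(\xi)/\varphi'(0)|\le C(1-|\xi|)^{-3}$ (Koebe). If $\zeta+\sum_{m\ge1}b_m\zeta^{-m}$ is univalent on $|\zeta|>1$, then $|b_m|\le1$ and all omitted values have modulus at most $2$. If a function vanishes on a continuum $K$ and is at least $L$ on $|z|=R$, with $R$ large, then its Dirichlet integral is at least $2\pi L^2/(\log(R/\diam K)+C)$ (Gr\"otzsch).

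\subsection{From cacti to polynomials}

Consider the monic polynomials $p$ of degree $n$ with no $z^{n-1}$ term whose critical values lie in
\[
\{a_1,a_2,a_3\}=\{-u,u,\ii\}.
\]
Here $u\in(0,1/12]$ is a small constant, fixed in Lemma~\ref{lem:gadget}. For each such $p$ there is a univalent function
\[
Z(\zeta)=\zeta+\sum_{m\ge1}b_m\zeta^{-m}\quad\text{on }|\zeta|>1,\qquad p(Z(\zeta))=\zeta^n.
\]
Cut the plane along the three rays going radially outwards from the $a_i$. The preimage of the cut plane has $n$ components. Call the one containing $Z(t\zeta_x)$ for $t>1$ \emph{sheet} $x$, where $\zeta_x=\exp(\ii(3\pi/4+2\pi x)/n)$. Crossing the $i$-th ray anticlockwise permutes the sheets by a permutation $\sigma_i$. By Riemann's existence theorem, $p\mapsto(\sigma_1,\sigma_2,\sigma_3)$ is a bijection onto the cacti of size $n$. Moreover, among normalised polynomials whose critical points have given multiplicities, the values at these points are local holomorphic coordinates. See \cite[Chapters 1 and 5]{LZ04} for both facts. By Lemma~\ref{lem:cactus}, each $b_m$ is a function on $\Omega_n$.

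Split the disc $|v|\le2$ into three closed sectors by the radii at angles $-\pi/2$, $\pi/4$ and $3\pi/4$. The components of the preimage of the sector containing $a_i$ correspond to the cycles $B$ of $\sigma_i$. We call them \emph{tiles} and denote them by $\tau_B$. Sheet $x$ contains one zero $z_x$ of $p$, at which its three tiles meet. Put $\delta_x=1/|p'(z_x)|$. If $|B|=k$ and $x,y\in B$, then
\begin{equation}\label{eq:koebe}
\diam\tau_B\le Ck^4\delta_x,\qquad\delta_y\le Ck^4\delta_x.
\end{equation}
To see this, let $\chi$ map $\mathbb D$ conformally onto the plane minus the other two rays, with $\chi(0)=a_i$. There is a univalent $\varphi$ on $\mathbb D$ with $p(\varphi(\xi))=\chi(\xi^k)$ and $\tau_B\subseteq\varphi(\{|\xi|\le1-c/k\})$. Koebe's theorem gives $\diam\tau_B\le Ck^2|\varphi'(0)|$ and $ck^{-2}\le\delta_x/|\varphi'(0)|\le Ck^2$.

The key estimate is the following.

\begin{lemma}\label{lem:tiles}
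We have $\Ex\sum_B|B|(\diam\tau_B)^4\le C/n$, where $B$ runs over the cycles of all colours.
\end{lemma}

\subsection{Bound the tiles}

A \emph{gadget} is a component of $p^{-1}(\mathbb D)$ on which $p$ has degree two. Equivalently, it is an orbit of size two of the group generated by $\sigma_1$ and $\sigma_2$. For a gadget $G$, let $\delta_G$ be the larger $\delta_x$ of its two sheets.

\begin{lemma}\label{lem:gadget}
If $u$ is a small enough constant, then $\Ex\sum_G\delta_G^4\le C/n$.
\end{lemma}

\begin{proof}
For now let $u$ vary in $\mathbb C\setminus\{0,\pm\ii\}$. There are always $C_{2,n}$ polynomials, and locally they depend holomorphically on $u$. Let $nF(p)$ be the coefficient of $z^{n-2}$. For $|u|\le1$ we have $F=-b_1$, so by scaling $|F|\le\max(1,|u|)^{2/n}$. Thus $\Ex|F|^2$ extends to a subharmonic function of $u\in\mathbb C$. Its mean $M(r)$ over $|u|=r$ is convex in $\log r$, whence
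\begin{equation}\label{eq:convex}
M(e/6)-M(1/6)\le M(e^n/6)/n\le e^4/n.
\end{equation}

Let $0<|u|<1/2$, and suppose that $p$ has $h$ gadgets. Each contains one simple critical point, with value $\pm u$. These values can be moved independently in $\mathbb D$ while all other critical values stay fixed. To do so, compose $p$ on each gadget with a homeomorphism of $\mathbb D$ that is the identity near the boundary, and uniformise. This gives a holomorphic family $p_t$, $t\in\mathbb D^h$, with $|F(p_t)|\le1$.

Our polynomials are therefore partitioned into cubes $\{p_t:t\in\{\pm u\}^h\}$. Expand $F$ in the Walsh basis of each cube, and let $V_s(u)$ be the contribution of the terms of degree $s$ to $\Ex|F|^2$. Writing $p^G$ for $p$ with the critical value of $G$ negated, we have
\[
\sum_sV_s=\Ex|F|^2,\qquad\sum_ssV_s=\frac14\Ex\sum_G|F(p)-F(p^G)|^2.
\]
Locally, $V_s$ is a sum of squared moduli of holomorphic functions of $u$. Cauchy's estimates in $t$ show that $V_s/|u|^{2s}$ is bounded near $0$, so this quotient is subharmonic on $|u|<1/2$. The circle means thus satisfy $\bar V_s(e/6)\ge e^{2s}\bar V_s(1/6)\ge(1+2s)\bar V_s(1/6)$. By \eqref{eq:convex}, $\sum_ss\bar V_s(1/6)\le C/n$. Since $\sum_ssV_s$ is subharmonic,
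\begin{equation}\label{eq:toggle}
\Ex\sum_G|F(p)-F(p^G)|^2\le C/n\qquad\text{for }0<|u|\le1/12.
\end{equation}

It remains to bound one difference from below. Move the critical value $t$ of $G$ within $|t|\le1/2$. Let $z_*$ be its critical point and $q_j=p^{(j)}(z_*)$. The derivative $\partial_tp$ has degree at most $n-2$, equals $1$ at $z_*$, and vanishes at each other zero of $p'$ to at least the same order. Hence $\partial_tp=p'(z)/(q_2(z-z_*))$, which gives
\[
\partial_tF=\frac1{q_2},\qquad\partial_t\log q_2=\frac{q_4}{3q_2^2}-\frac{q_3^2}{2q_2^3}.
\]
The equation $p(\varphi(\xi))=t+\xi^2$ defines a univalent map $\varphi$ from $|\xi|<2^{-1/2}$ into $G$, with $\varphi'(0)^2=2/q_2$. So $|p|\le1$ on a disc of radius $c|q_2|^{-1/2}$ about $z_*$, and $|q_j|\le C|q_2|^{j/2}$ for $j=3,4$. Thus $|\partial_t\log q_2|$ is bounded by an absolute constant. For small $u>0$ it follows that $|F(p)-F(p^G)|\ge u/|q_2|$. Fix such a $u$. Koebe's theorem for $\varphi$ gives $\delta_G^2\le C/|q_2|$, and \eqref{eq:toggle} finishes the proof.
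\end{proof}

To pass from gadgets to arbitrary tiles, we insert gadgets into a tile. A large cycle admits so many insertions that the powers of $k$ in \eqref{eq:koebe} are absorbed.

\begin{proof}[Proof of Lemma~\ref{lem:tiles}]
Let $B=(x_1\cdots x_k)$ have colour $i$, where $x_1$ is its parent in the rooted cactus. Choose $1\le k_1\le\dots\le k_{17}\le k$. Cutting the list after these positions gives cycles $B_0,\dots,B_{17}$ of colour $i$, some possibly empty so far. For each $j\in[17]$, add a new sheet $y$ as the last child of $B_{j-1}$ and a new sheet $y'$ as the parent of $B_j$, and link them as follows. If $i=3$, make $(y\,y')$ a cycle of colour $1$. Otherwise add two more sheets, a cycle $(y\,y'\,y'')$ of colour $3$ and a cycle $(y''\,y''')$ of colour $1$. All other cycles through new sheets are fixed points.

The result is a cactus of size $\tilde n\in\{n+34,n+68\}$, with a gadget $G_j$ in each link. Let $\tilde p$ be its polynomial, and let $\tilde K$ be the union of its new tiles, including those of $B_0,\dots,B_{17}$. This set is connected. We claim that
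\begin{equation}\label{eq:surgery}
\diam\tau_B\le C\diam\tilde K.
\end{equation}
Given this, \eqref{eq:koebe} yields $(\diam\tau_B)^4\le Ck^{16}\sum_j\delta_{G_j}^4$, since each $B_j$ contains a sheet of a link. There are at least $k^{17}/17!$ choices of cuts. The new cactus, the colour $i$, an index $j$ and the gadget $G_j$ determine all the data, by following parents and last children. Since $C_{2,\tilde n}\le C\,C_{2,n}$, summing and applying Lemma~\ref{lem:gadget} at size $\tilde n$ proves the lemma.

To prove \eqref{eq:surgery}, we build a quasiconformal map $\Phi:\mathbb C\setminus\tau_B\to\mathbb C\setminus\tilde K$. On the old tiles, let $\Phi$ be the conformal identification with $\tilde p\circ\Phi=p$. On the cylinder $|p|\ge2$ use the coordinates $\log p=\log2+y+\ii\theta$, with $\theta$ modulo $2\pi n$, and similarly for $\tilde p$. The arcs of old tiles appear in the same order on both boundary circles. All but at most $18$ arcs of $\tau_B$ correspond to arcs of $\tilde K$ of the same length, and the rest to longer arcs of bounded length. So the boundary correspondence extends to a piecewise linear map $\beta$ with $\beta(\theta+2\pi n)=\beta(\theta)+2\pi\tilde n$. It has $1\le\beta'\le C$, and $\beta'=1$ outside $O(1)$ bounded intervals per period. Put
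\[
\Phi(y,\theta)=\Big(y,\ \frac1{2y}\int_{-y}^y\beta(\theta+s)\,ds\Big),\qquad0<y\le\pi n.
\]
At height $y$ the dilatation is $1+O(1/(1+y))$, and it equals $1$ outside a set of length $O(1+y)$. At $y=\pi n$ the map is affine in $\theta$ with slope $\tilde n/n$, so it continues conformally to $y\ge\pi n$. Then $|\Phi(z)|\asymp|z|$ near infinity.

Let $z_0\in\tilde K$ be a zero of $\tilde p$, and let $D=2\diam\tilde K$. For large $R$, truncate $\log(|z-z_0|/D)$ to the range $[0,L]$, where $L=\log(R/D)$. This function has Dirichlet integral $2\pi L$. The exterior map of $\tilde p$ omits $z_0$. So by Koebe's theorem the gradient in cylinder coordinates is $O(1/(1+y))$ for $0\le y\le\pi n$. Composing with $\Phi$ therefore adds at most $C\int_0^\infty(1+y)^{-2}dy$ to the Dirichlet integral. The composition extends by zero to $\tau_B$ and equals $L$ on $|z|=CR$. By Gr\"otzsch's bound,
\[
2\pi L+C\ge\frac{2\pi L^2}{\log(R/\diam\tau_B)+C}.
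\]
Letting $R\to\infty$ gives \eqref{eq:surgery}.
\end{proof}

\subsection{Energy and variance}

\begin{lemma}\label{lem:energy}
For each $m$, we have $\cE(b_m)\le C_m/n$.
\end{lemma}

\begin{proof}
Let $K_x$ be the closure of the part of sheet $x$ where $|p|\le2$. It lies in the three tiles at $z_x$, so $\Ex\sum_x(\diam K_x)^4\le C/n$ by Lemma~\ref{lem:tiles}. Consider a slide $T\sim T'$, take $Y$ from Lemma~\ref{lem:cactus}, and let $r=\max_{x\in Y}\diam K_x$. It suffices to show that $|b_m(T)-b_m(T')|\le C_mr^2$. As $|b_m|\le1$, we may assume that $r$ is small.

The two coverings agree over $|v|>2$, and the sheets outside $Y$ are glued in the same way in both. Identifying them gives a univalent map $\Phi(z)=z+O(1/z)$ on $\mathbb C\setminus\bigcup_{x\in Y}K_x$, with $Z_{T'}=\Phi\circ Z_T$ on $|\zeta|>2$. Cover the omitted set by at most $28$ discs of radius $R=r$ centred at zeros of $p$. While two centres are within $500R$, drop one of them and multiply $R$ by $501$. At the end $R\le Cr$.

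Let $\Gamma_j$ and $\Gamma_j'$ be the circles of radii $2R$ and $250R$ about the centres. Let $\mu$ be the maximum of $|\Phi(z)-z|$ on the $\Gamma_j'$. The curve $\Phi(\Gamma_j')$ surrounds $\Phi(\Gamma_j)$, so $\diam\Phi(\Gamma_j)\le500R+2\mu$. For $z$ outside all $\Gamma_j$, Cauchy's formula gives
\[
|\Phi(z)-z|\le\sum_j\frac{2R(500R+2\mu)}{\operatorname{dist}(z,\Gamma_j)}.
\]
On the $\Gamma_j'$ this reads $\mu\le\frac{56}{248}(500R+2\mu)$, so $\mu\le CR$. Hence $|\Phi(z)-z|\le Cr^2$ for $|z|\ge5$. So $|Z_{T'}-Z_T|\le Cr^2$ on $|\zeta|=10$, which bounds the coefficients.
\end{proof}

\begin{lemma}\label{lem:variance}
For some $m\le C$, we have $\Ex b_m=0$ and $\Ex|b_m|^2\ge c$.
\end{lemma}

\begin{proof}
With $\omega=e^{2\pi\ii/n}$, the map $p(z)\mapsto p(\omega z)$ permutes our polynomials and multiplies $b_m$ by $\omega^{-m-1}$. So $\Ex b_m=0$ for $m<n-1$. It remains to show that $Z$ is often far from the identity.

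Let $\mathcal D$ be the set of pairs $(a,b)\in[0.1n,0.2n]\times[0.6n,0.7n]$ such that a diagonal joins the point $a$ to the white vertex after the point $b$. Each pair belongs to $\mathcal D$ with probability of order $n^{-3/2}$. Two such diagonals are nested, with $s=|a-a'|+|b-b'|$ faces between them. Both appear with probability $O(n^{-3/2}s^{-3/2})$. So $\Ex|\mathcal D|\asymp\sqrt n$, and for $r\ge1$,
\begin{equation}\label{eq:pairs}
\Ex\#\{((a,b),(a',b'))\in\mathcal D^2:\min(|a-a'|,|b-b'|)\le r\}\le C\sqrt{nr}.
\end{equation}
Taking $r=n$, the second moment method gives $|\mathcal D|\ge c\sqrt n$ with probability at least $c$.

If $(a,b)\in\mathcal D$, then $a+1=l_w$ and $b=r_{w'}$ for right children $w,w'$ of $a$. The sheets $a+1$ and $b$ are thus joined by a chain of three tiles. By Lemma~\ref{lem:tiles}, the largest tile diameter tends to $0$ in probability. So does the largest value of $|Z(2^{1/n}\zeta_{a+1})-Z(2^{1/n}\zeta_b)|$ over $\mathcal D$.

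Fix a small $\varepsilon>0$. For each pair in $\mathcal D$, consider the two curves $Z(t\zeta_{a+1})$ and $Z(t\zeta_b)$ for $2^{1/n}\le t\le e^\varepsilon$. In the coordinate $w=\log p$, cover $\log2\le\operatorname{Re}w\le\varepsilon n$ by dyadic boxes whose sides are comparable to $\operatorname{Re}w$. Let $n_\square$ be the number of curves that meet a box. By the mean value inequality, the length of a curve within a box is at most $C$ times the square root of the area of the image of a slightly larger box. These areas have bounded sum. By Cauchy--Schwarz and \eqref{eq:pairs}, the total length $\ell$ of all the curves satisfies
\[
\Ex\ell^2\le C\Ex\sum_\square n_\square^2\le C\sum_{1\le2^j\le\varepsilon n}\sqrt{n2^j}\le Cn\sqrt\varepsilon.
\]
Hence, for a small constant $\varepsilon$, with probability at least $c$ some pair in $\mathcal D$ satisfies $|Z(e^\varepsilon\zeta_{a+1})-Z(e^\varepsilon\zeta_b)|\le1/2$. Since $|\zeta_{a+1}-\zeta_b|\ge3/2$, this forces $\sum_m|b_m|e^{-\varepsilon m}\ge1/2$. As $|b_m|\le1$, the terms beyond some constant index contribute at most $1/4$, and the lemma follows.
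\end{proof}

Proposition~\ref{prop:lower} follows from Lemmas~\ref{lem:energy} and~\ref{lem:variance}, applied to the real and imaginary parts of $b_m$. We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:lower}, $\cL$ has a mean-zero eigenfunction $f$ with eigenvalue $O(1/n)$. Lemmas~\ref{lem:compare} and~\ref{lem:agmon} give $\cE_\FM(f)\le Cn^{-2}\|f\|^2$. Thus $\lambda(P_\FM)=O(n^{-2})$, and \eqref{eq:rel} gives the lower bound on $t_{\rm mix}(\varepsilon)$. By Lemma~\ref{lem:compare} and Proposition~\ref{prop:ent}, the log-Sobolev constant is $\Omega(n^{-2})$. So it and the spectral gap are both $\Theta(n^{-2})$.

For the upper bound, fix a starting tree $S$. Let $h_t^S=P_\FM^t(S,\cdot)/\pi$ and $y_t=\log\|h_t^S\|^2$, so that $y_0\le2n$. Since $P_\FM$ is positive semidefinite, $\|h_{t+1}^S\|^2\le\|h_t^S\|^2-\cE_\FM(h_t^S)$. Since $\Ex h_t^S=1$, Jensen's inequality gives $\Ent(h_t^S)^2\ge y_t\|h_t^S\|^2$. Proposition~\ref{prop:ent} and Lemma~\ref{lem:compare} therefore yield, for every $j\ge0$,
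\[
y_t-y_{t+1}\ge\frac{c\,(y_t-7^j\beta_0)}{(0.77)^jn^2}.
\]
So $y_t$ spends at most $C(0.77)^jn^2+1$ steps in $[2\cdot7^j\beta_0,\,2\cdot7^{j+1}\beta_0]$. Only $O(\log n)$ of these intervals are visited, and so $y_t\le2\beta_0$ after $O(n^2)$ steps. The spectral gap then gives $\|h_t^S-1\|^2\le\varepsilon$ for $t\ge Cn^2\log(1/\varepsilon)$. Finally, by reversibility,
\[
\big|P_\FM^{2t}(S,T)/\pi(T)-1\big|=\big|\langle h_t^S-1,h_t^T-1\rangle\big|\le\varepsilon.\qedhere
\]
\end{proof}

The flip walk on quadrangulations has transition matrix $I-\cL/(n-1)$. It is positive semidefinite with Dirichlet form $\cE/(n-1)$, so the same proof applies to it.

\end{document}
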